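\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Heights above rational points of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the successive minima of a vector bundle on an abelian variety grow along a subgroup of finite rank: after division by the canonical height, they converge to the Harder--Narasimhan slopes of the bundle. This finds, for every linear system, the asymptotic least height of a member through a generic rational point, a problem raised for pencils by Corvaja and Zannier. In Picard number one it gives the optimal constant in the linear height bound for rational points on hyperplane sections. We also prove an asymptotic formula for all heights on a ramified cover of an abelian variety.
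\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over $\Qb$, let $L$ be a symmetric very ample line bundle on $A$ with canonical height $\hh$, and let $\Gamma\subset A(\Qb)$ be a subgroup of finite rank, such as the group of points over a number field. A sequence of points of a variety is \emph{generic} if every proper closed subset contains only finitely many of its terms. The method of Vojta \cite{Vojta} and Faltings \cite{Faltings} shows that a fixed divisor contains few points of $\Gamma$. Thus a divisor of given degree through a generic point $P\in\Gamma$ must have large height, and it is natural to ask how large.

The members of a pencil are the fibres of a rational function $f$, so in that case one is asking for a lower bound for $h(f(P))$. Corvaja and Zannier \cite{CZ26} single out such a bound as the missing piece in their study of value sets, and point out that Vojta's conjectures would supply it. The obstacle is cancellation between numerator and denominator. On tori this is controlled by the Subspace Theorem \cite{BCZ,CZ05,Levin}, while on abelian varieties Silverman \cite{Silverman} controlled it assuming Vojta's conjectures. A linear lower bound with an unspecified small constant can be extracted from work of R\'emond \cite{Remond00,Remond03}. We consider the sharp form of the problem, in any number of parameters.

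\begin{question}
Given a linear system on $A$, what is the asymptotic least height of a member through a generic point of $\Gamma$?
\end{question}

Beyond pencils, cancellation is no longer the only issue. The members through $P$ form a lattice, and we must decide whether it has an unusually short vector. We show that this happens only when geometry forces it.

For a divisor class $D$, let $q_D$ be the quadratic part of its canonical height. We say that a sequence $P_n\in\Gamma$ has \emph{direction} $\xi\in\Gamma\otimes\R$ if
$$H_n:=\hh(P_n)\to\infty\qquad\text{and}\qquad P_n/\sqrt{H_n}\to\xi .$$
Every sequence of unbounded height has a subsequence with a direction. A direction defines a real curve class $\alpha$ by $\alpha(D)=q_D(\xi)$, and hence a slope $\alpha(\det F)/\operatorname{rank}F$ for torsion-free sheaves $F$.

Let $F$ be a torsion-free coherent sheaf of rank $r$, locally free on the dense open set $U$. Let $X_F$ be the closure of $\PP(F|_U)$ in $\operatorname{Proj}\Sym F$, so that its points over $P\in U$ are the lines in $F_P^\vee$. Let $h_F$ be a height on $X_F$ attached to $\OO(1)$. The \emph{$i$-th minimum} $\lambda_i(F,P)$ is the infimum of those $\lambda$ for which there are $i$ independent lines $x\subset F_P^\vee$, defined over $\Qb$, with $h_F(x)\le\lambda$.

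\begin{mthm}\label{thm:minima}
Let $P_n\in\Gamma$ be a sequence which is generic in $A$ and has a direction. Let $\mu_1\le\dots\le\mu_r$ be the Harder--Narasimhan slopes of $F$ with respect to $\alpha$, listed with multiplicity. Then
$$\lim_{n\to\infty}\frac{\lambda_i(F,P_n)}{\hh(P_n)}=\mu_i\qquad(1\le i\le r).$$
\end{mthm}

Suppose a linear system is given by a space of sections $W$, and let $E\subset W\otimes\OO_A$ be the kernel of evaluation. Take for $F$ the image of $W^\vee\otimes\OO_A\to E^\vee$. The points of $X_F$ above a general $P$ are then the members $D$ through $P$, and $h_F$ is the height $h(D)$ of the coefficient vector. So the answer to the Question is $(\mu_1+o(1))\hh(P)$. When $F$ is semistable, this says that Siegel's lemma cannot be improved at generic points of $\Gamma$. Read in the other direction, it is a sharp height bound in Faltings's theorem.

\begin{mthm}\label{thm:sharp}
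Suppose that $A$ has Picard number one, and put $\nu=h^0(L)-1$. For every $\varepsilon>0$ there is a constant $C$ such that
$$\hh(P)\le(\nu+\varepsilon)\,h(D)+C$$
for all $D\in|L|$ defined over $\Qb$ and all $P\in\Gamma\cap D$. If $\Gamma$ has positive rank, then $\nu$ cannot be replaced by a smaller number.
\end{mthm}

On an abelian surface the smooth members of $|L|$ are curves of genus $\gamma=\nu+2$, so the best constant for their rational points is $\gamma-2$. The constant $C$ is not effective.

The same argument applies to ramified covers. On a curve, all heights are asymptotically proportional to degrees; this underlies Bombieri's approach to irreducibility theorems \cite{Bombieri}. Nothing of the kind holds for arbitrary algebraic points in higher dimension, but it does hold above $\Gamma$.

\begin{mthm}\label{thm:covers}
Let $\pi:X\to A$ be a surjective, generically finite morphism of projective varieties of degree $d$, and let $N$ be a line bundle on $X$. For every $\varepsilon>0$ there are a proper closed subset $Z\subset X$ and a constant $C$ such that
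$$\Big|h_N(x)-\frac1d\,q_{\pi_*c_1(N)}(\pi(x))\Big|\le\varepsilon\,\hh(\pi(x))+C$$
for all $x\in\pi^{-1}(\Gamma)\setminus Z$.
\end{mthm}

The cases $r=1$ of Theorem \ref{thm:minima} and $d=1$ of Theorem \ref{thm:covers} amount to the bound for greatest common divisors considered in \cite{Silverman}. Our concern is with higher rank and higher degree.

The proofs follow the method of Vojta and Faltings, with small sections supplied by arithmetic bigness as in \cite{Yuan25}. The line bundle we need is positive only on average. We prove that it is big by combining a law of large numbers with the holomorphic Morse inequalities. This combination was used for jet differentials by Demailly \cite{Demailly11}, and the law of large numbers plays a related role in \cite{FW}.

Section 2 fixes conventions and states the results we quote. In Section 3 we estimate the volume of Vojta's line bundle and deduce a general height inequality. Theorems \ref{thm:minima} and \ref{thm:sharp} are derived from it in Section 4, and Theorem \ref{thm:covers} in Section 5.

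\section{Background}

This section collects the facts about heights and slopes that we use, followed by four theorems from the literature. Varieties are irreducible and defined over $\Qb$ unless we say otherwise.

\subsection{Heights and metrics}
On a projective variety, $h\ge0$ denotes a height attached to some ample line bundle. The height of a polynomial is the projective height of its coefficients. Sums over $v$ run over the places of a number field $K$ over which the objects in question are defined, with weights $n_v=[K_v:\Q_v]/[K:\Q]$. We write $c_v$ for nonnegative constants which depend only on the place of $\Q$ below $v$ and vanish for almost all such places.

We use adelic line bundles as in \cite{Zhang}, and divide intersection numbers by $[K:\Q]$. A very ample bundle has a \emph{standard} metric, given by the maximum norm in a basis of sections, and $L$ has its canonical metric. Both are nef. The canonical metric makes
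\begin{equation}\label{eq:parallelogram}
(sP+s'P')^*L+(sP-s'P')^*L\simeq 2s^2P^*L+2s'^2P'^*L
\end{equation}
an isometry on $A\times A$ for all integers $s,s'$, where $P,P'$ are the projections. For a nonzero section $\sigma$ of an adelic line bundle, put $h(\sigma)=\sum_vn_v\log\|\sigma\|_{v,\sup}$.

\subsection{Slopes}
Effective divisors on $A$ are nef, and $q_D\ge0$ for nef $D$. Hence $\alpha$ is a movable class. By \cite{GKP}, Harder--Narasimhan filtrations exist with respect to $\alpha$, and tensor products of semistable sheaves are semistable modulo torsion. Writing $\mu_{\min}$ for the least slope, it follows that
\begin{equation}\label{eq:sym}
\text{every nonzero torsion-free quotient of $\Sym^kF$ has slope at least $k\mu_{\min}(F)$.}
\end{equation}

\subsection{Four tools}
The first is Vojta's inequality in the form due to R\'emond. Norms and scalar products come from an ample canonical height.

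\begin{theorem}[\cite{Remond00}]\label{thm:vojta}
Let $W$ be a subvariety of an abelian variety, and let $Z_W$ be the union of the positive-dimensional cosets contained in $W$. There are $l$ and $C$ such that no points $z_1,\dots,z_l\in(W\setminus Z_W)(\Qb)$ satisfy
$$|z_1|\ge C,\qquad |z_{i+1}|\ge C|z_i|,\qquad\langle z_i,z_{i+1}\rangle\ge(1-1/C)|z_i||z_{i+1}|\qquad(i<l).$$
\end{theorem}

The set $Z_W$ is closed, and is not all of $W$ when $W$ has finite stabilizer \cite{Kawamata}.

\begin{theorem}[\cite{Demailly85}]\label{thm:morse}
Let $V$ be a line bundle on a compact complex manifold of dimension $D$, with a smooth metric of Chern form $\omega$. Then $\vol(V)$ is at least the integral of $\omega^D$ over the set where $\omega$ has at most one negative eigenvalue.
\end{theorem}

The next statement is Yuan's inequality \cite[Theorem 2.2]{Yuan08}, in its adelic form, combined with Minkowski's theorem.

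\begin{theorem}\label{thm:yuan}
Let $\overline{V}_+,\overline{V}_-$ be nef adelic line bundles on a projective variety of dimension $D$, with $V_\pm$ ample and $V=V_+-V_-$ big. If $\lambda>\overline{V}_+^{\,D}\cdot\overline{V}_-/\vol(V)$, then for some $k\ge1$ there is a nonzero section $\sigma$ of $kV$ with $h(\sigma)\le k\lambda$.
\end{theorem}

On a product of $m$ smooth varieties, the \emph{index} of a section at a point, with weights $d_1,\dots,d_m$, is the least value of $\sum_i|j_i|/d_i$ over the multi-indices $(j_1,\dots,j_m)$ of its nonzero Taylor coefficients. We use the following consequence of the arithmetic product theorem. The hypersurface in it comes from specializing the Chow form of a proper factor of the product variety which that theorem produces.

\begin{theorem}[\cite{Faltings,Evertse}]\label{thm:product}
Given $m$, $e$ and $\iota>0$, there is $C$ with the following property. Let $\Phi\neq0$ be a form on $(\PP^e)^m$ of multidegree $(d_1,\dots,d_m)$, where $d_i/d_{i+1}\ge C$. Suppose that $\Phi$ has index at least $\iota$ at $(z_1,\dots,z_m)$ with weights $d_i$. Then for some $i$ there is a form $\Psi\ne0$ on $\PP^e$ with
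$$\Psi(z_i)=0,\qquad\deg\Psi\le C,\qquad d_i\,h(\Psi)\le C(d_1+h(\Phi)).$$
\end{theorem}

\section{Estimates for Vojta's line bundle}\label{sec:estimates}

Throughout this section, $\pi:X\to A$ is a morphism of projective varieties, $P_n\in\Gamma$ has direction $\xi$, and $x_n\in\pi^{-1}(P_n)$ satisfies $h(x_n)=O(H_n)$. We call a sequence \emph{small} if its height is $o(H_n)$. By Noetherian induction, every sequence in a variety has a subsequence which is generic in its closure, and we pass to such subsequences freely.

\subsection{A minimal family}
We first place the points $x_n$ on subvarieties of small height and least possible dimension.

Let $B\subset A$ be an abelian subvariety of least dimension such that $\xi$ maps to zero in $(A/B)(\Qb)\otimes\R$. Then $g:=\dim B\ge1$. By Poincar\'e reducibility we can write $P_n=Q_n+\tau_n$, where $\tau_n$ is small, $Q_n\in B(\Qb)$, and $Q_n/\sqrt{H_n}\to\xi$. The formula $\alpha(D)=q_D(\xi)$ defines $\alpha$ on $\NS(B)$ too, compatibly with restriction from $A$.

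\begin{lemma}\label{lem:dominant}
Let $t_n$ be a small sequence, generic in a projective variety $T$. If $(Q_n,t_n)$ is generic in a subvariety $W\subset B\times T$, then $W=B\times T$.
\end{lemma}

\begin{proof}
Choose a transcendence basis $u=(u_1,\dots,u_k)$ of $\Qb(T)$, and a curve $\mathcal C$ of genus two with a map onto $\PP^1$. Embed $\mathcal C$ in its Jacobian $J$, and lift $u(t_n)$ to a small sequence $w_n\in\mathcal C^k$. We may assume that $(Q_n,w_n)$ is generic in a subvariety $W'\subset B\times\mathcal C^k$. Then $W'$ maps onto $\mathcal C^k$, and $\dim W'=\dim W$.

As $\mathcal C^k$ has finite stabilizer in $J^k$, the identity component of the stabilizer of $W'$ is $B_1\times0$ for some $B_1\subset B$. If $B_1=B$ we are done. Otherwise the image $W''$ of $W'$ in $(B/B_1)\times J^k$ has finite stabilizer, so the images $z_n$ of our points eventually avoid $Z_{W''}$. By minimality of $B$, the vectors $z_n/\sqrt{H_n}$ have a nonzero limit. A sparse enough subsequence then contradicts Theorem \ref{thm:vojta}.
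\end{proof}

This lemma is a form of R\'emond's theorem on cones around $\Gamma$ \cite{Remond03}.

\begin{lemma}\label{lem:family}
After passing to a subsequence, there are projective varieties $Y$ and $T$, with $Y$ smooth, morphisms
$$x:Y\to X,\qquad t:Y\to T,\qquad\tau:T\to A,\qquad p:Y\to\PP^e,$$
and a generic sequence $y_n\in Y$ with $x(y_n)=x_n$ and $h(y_n)=O(H_n)$, such that:
\begin{enumerate}
\item[(a)] $(x,t)$ is birational onto its image, and $(p,t)$ is surjective and generically finite;
\item[(b)] $t_n=t(y_n)$ is small, and $\tau(t_n)=\tau_n$;
\item[(c)] over a dense open set $T^\circ\subset T$, the map $t$ is smooth with irreducible fibres $Y_t$, each $p|_{Y_t}$ is generically finite of the same degree $\delta$, and $\beta=\pi\circ x-\tau\circ t$ maps each $Y_t$ onto $B$;
\item[(d)] for every $D$ there is $c>0$ such that, for large $n$, every nonzero form of degree at most $D$ vanishing at $p(y_n)$ has height at least $cH_n$.
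\end{enumerate}
\end{lemma}

\begin{proof}
Consider all subsequences, all projective varieties $T$ with a morphism $\tau:T\to A$, and all small generic sequences $t_n\in T$ with $\tau(t_n)=\tau_n$, such that $(x_n,t_n)$ is generic in its closure $Y_0$. Choose these so that $e=\dim Y_0-\dim T$ is least.

Choose $e$ rational functions on $Y_0$ which are algebraically independent over $\Qb(T)$. Let $Y\to Y_0$ be a resolution on which they define a morphism $p$. For large $n$, the point $(x_n,t_n)$ lies in the open set where this resolution is an isomorphism. Its lift $y_n$ therefore has height $O(H_n)$. Replace $T$ by the Stein factorization of $Y\to T$. This changes neither $e$ nor the smallness of $t_n$. Now (a) and (b) hold, and (c) follows from generic smoothness and Lemma \ref{lem:dominant}.

If (d) fails, then along a subsequence there are small forms $\Psi_n\neq0$ of a fixed degree with $\Psi_n(p(y_n))=0$. Replace $t_n$ by $(t_n,\Psi_n)$. The general fibre of the new family lies in the image of a set $Y_t\cap\{\Psi\circ p=0\}$, which has dimension less than $e$. This contradicts the choice of $e$.
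\end{proof}

We keep this notation for the rest of the section, and put $f=e-g$.

\subsection{Positivity on average}
Call a line bundle $N$ on $Y$ \emph{fibrewise positive} if, for some $t_0\in T^\circ(\C)$, its restriction to $Y_{t_0}$ has a smooth metric whose Chern form $\omega$ is positive definite on $\ker d\beta$ almost everywhere. This is no condition when $f=0$. Let $d_N>0$ be the degree of $N^f$ on a general fibre of $\beta|_{Y_t}$, and put
$$\eta(N)=\frac{\beta_*\big(c_1(N|_{Y_t})^{f+1}\big)}{(f+1)\,d_N}\in\NS(B)_\Q .$$
This class does not depend on $t\in T^\circ(\C)$. It satisfies $\eta(kN+\beta^*D)=k\eta(N)+D$ for $k\ge1$.

Take $m\ge3$, points $t_1,\dots,t_m\in T^\circ$, and positive integers $b,s_1,\dots,s_m$. Put $a_i=s_i^2$. On $Z=Y_{t_1}\times\dots\times Y_{t_m}$ define
$$M_\pm=\sum_{i\in\mathbb Z/m}(s_i\beta_i\pm s_{i+1}\beta_{i+1})^*L,\qquad V=bM_-+\sum_{i=1}^ma_iN_i,$$
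where a subscript $i$ denotes pullback from the $i$-th factor.

\begin{lemma}\label{lem:volume}
Suppose that $N$ is fibrewise positive and $\eta(N)$ is ample. There are $m$, $b$ and $c>0$ such that $\vol(V)\ge c\prod_ia_i^e$ for all $t_i$ and all $s_i$.
\end{lemma}

\begin{proof}
Give $L|_B$ a metric with translation-invariant Chern form $\omega_B$. Extend the metric of $N$ smoothly to the fibres near $Y_{t_0}$. For $t_i$ near $t_0$, the Chern form of $V$ at any point is obtained from the one for $s_1=\dots=s_m=1$ by scaling the $i$-th tangent space by $s_i$. So the integral in Theorem \ref{thm:morse} equals $I(t_1,\dots,t_m)\prod a_i^e$, where $I$ is continuous and independent of the $s_i$.

It suffices to find $m$ and $b$ with $I(t_0,\dots,t_0)>0$. Indeed, the bound then holds on a Euclidean neighbourhood of $(t_0,\dots,t_0)$. For given $s_i$, a very general point of that neighbourhood minimizes $h^0(kV)$ over $(T^\circ)^m$ for all $k$, by semicontinuity. So the bound holds everywhere.

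At almost every $y\in Y_{t_0}$, the map $d\beta$ identifies the $\omega$-orthogonal complement of $\ker d\beta$ with $\operatorname{Lie}B=\C^g$. Let $\theta(y)$ be the Hermitian matrix of $\omega$ on this complement. We regard $\theta$ as a random matrix, using the probability measure proportional to $\omega^f\wedge\beta^*\omega_B^g$. For an invariant form $\phi$ on $B$ of bidegree $(g-j,g-j)$, we have pointwise
$$\omega^{f+j}\wedge\beta^*\phi=\binom{f+j}{j}\,\omega^f\wedge\beta^*(\theta^j\wedge\phi).$$
The left side is a smooth form on a compact manifold. Hence every minor of $\theta$ is integrable. The case $j=1$ shows that $\E\theta$ is the invariant form in the class $\eta(N)$, which is positive definite.

Let $\theta_1,\dots,\theta_m$ be independent copies of $\theta$, and let $\mathcal H_b$ be the Hermitian form
$$b\sum_{i\in\mathbb Z/m}|z_i-z_{i+1}|^2+\sum_{i=1}^m\theta_i(z_i)$$
on $(\C^g)^m$, where $|\cdot|^2$ is given by $\omega_B$. With all $s_i=1$, the Chern form of $V$ is the orthogonal sum of $\mathcal H_b$ and the positive forms on the spaces $\ker d\beta_i$. So $I(t_0,\dots,t_0)$ is a positive multiple of $\E[\mathbf 1_b\det\mathcal H_b]$, where $\mathbf 1_b$ is the indicator of the event that $\mathcal H_b$ has at most one negative eigenvalue.

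Put $\bar\theta=\frac1m\sum\theta_i$. The first sum in $\mathcal H_b$ is semidefinite, and its kernel is the diagonal. Hence $\det\mathcal H_b$ is a polynomial in $b$ of degree at most $g(m-1)$, and the coefficient of $b^{g(m-1)}$ is $\gamma_m\det\bar\theta$ for a constant $\gamma_m>0$. Every coefficient is a linear combination of products of one minor from each $\theta_i$, and is integrable by independence. Moreover, if $\bar\theta>0$ then $\mathcal H_b>0$ for large $b$. Dominated convergence gives
\begin{equation}\label{eq:liminf}
\liminf_{b\to\infty}\frac{\E[\mathbf 1_b\det\mathcal H_b]}{\gamma_mb^{g(m-1)}}\ \ge\ \E\big[\mathbf 1_{\bar\theta>0}\det\bar\theta\big]-\E\big[\mathbf 1_{\bar\theta\not>0}\,|\det\bar\theta|\big].
\end{equation}

Now let $m\to\infty$. By the law of large numbers, $\bar\theta\to\E\theta$ in probability. Expanding by rows writes $\det\bar\theta$ as an average of $m^g$ determinants, each of whose rows is taken from some $\theta_i$. These are integrable, by Laplace expansion and independence, and only finitely many distributions occur among them as $m$ varies. So the variables $\det\bar\theta$ are uniformly integrable, and the right side of \eqref{eq:liminf} tends to $\det\E\theta>0$. Choose $m$ large, and then $b$ large.
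\end{proof}

\subsection{Local coordinates}
Let $u=(u_1,\dots,u_e)$ be the pullbacks by $p$ of the affine coordinates on $\PP^e$. We need a standard estimate for the size of the charts they define.

\begin{lemma}\label{lem:radius}
Let $\gamma_0,\dots,\gamma_l$ be a basis of sections of a very ample bundle on $Y$. For $y$ in a dense open subset of $Y$, there are radii $r_v(y)\in(0,1]$ with
$$\sum_vn_v\log(1/r_v(y))\le C(1+h(y))$$
and the following property. On the fibre $Y_{t(y)}$, the inverse of $u$ near $y$ is analytic on the open $v$-adic polydisc of radius $r_v(y)$. If $|\gamma_j(y)|_v$ is maximal, then on this polydisc every $|\gamma_i/\gamma_j|_v$ is at most $2$ for $v$ archimedean, and at most $1$ otherwise.
\end{lemma}

\begin{proof}
Choose affine coordinates $t$ on an open subset of $T$, and a primitive element $w$ of $\Qb(Y)$ over $\Qb(T)(u)$. A dense open subset of $Y$ is then given by polynomial conditions $\Phi(t,u,w)=0$, $\Delta(t,u,w)\ne0$. We may assume that $\partial\Phi/\partial w$ divides $\Delta$, and that all $\gamma_i/\gamma_j$ are polynomials in $t,u,w,1/\Delta$.

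Let $\Lambda_v$ be the maximum of $1$ and the $v$-adic absolute values of $t,u,w,1/\Delta$ at $y$. The contraction proof of the implicit function theorem makes $w$ analytic in $u$ on a polydisc of radius $\exp(-c_v)\Lambda_v^{-C}$, with Lipschitz constant at most $\exp(c_v)\Lambda_v^{C}$. After shrinking to a radius of the same shape, each $\gamma_i/\gamma_j$ varies by at most $1$. Finally $\sum n_v\log\Lambda_v=O(1+h(y))$.
\end{proof}

\subsection{The height inequality}

\begin{proposition}\label{prop:main}
If $N$ is fibrewise positive, then $\liminf h_N(y_n)/H_n\ge\alpha(\eta(N))$.
\end{proposition}

\begin{proof}
For $D\in\operatorname{Pic}B$ we have $h_{\beta^*D}(y_n)/H_n\to\alpha(D)$. We may therefore replace $N$ by an integral multiple of $N+\beta^*(\varepsilon L-\eta(N))$, with $\varepsilon>0$ rational. This reduces us to showing that the $\liminf$ is nonnegative when $\eta(N)$ is ample. Suppose instead that $h_N(y_n)\le-\varepsilon H_n$ along a subsequence, for some $\varepsilon>0$.

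Fix $m$ and $b$ as in Lemma \ref{lem:volume}. Write $N=N'-N''$ with $N',N''$ very ample and carrying standard metrics, and put $G=4b\beta^*L+N'$.

Choose terms $n_1<\dots<n_m$ of the subsequence and a real number $R$. Abbreviate $y_{n_i},t_{n_i},Q_{n_i},H_{n_i}$ to $y_i,t_i,Q_i,H_i$, and put $s_i=\lfloor\sqrt{R/H_i}\rfloor$. The constants $C$ and $c_v$ below are independent of these choices. The symbol $o(\cdot)$ refers to the limit in which $n_1$, all the ratios $H_{i+1}/H_i$, and $R/H_m$ tend to infinity. In this limit $a_iH_i\sim R$ and $s_iQ_i/\sqrt R\to\xi$. Consequently the point $y=(y_1,\dots,y_m)\in Z$ satisfies
\begin{equation}\label{eq:negative}
h_V(y)=b\sum_i\hh(s_iQ_i-s_{i+1}Q_{i+1})+\sum_ia_ih_N(y_i)\le-\varepsilon mR+o(R).
\end{equation}
Since $t_n$ is small, we also have
\begin{equation}\label{eq:S}
S:=\sum_ia_i(1+h(t_i))=o(R).
\end{equation}

\emph{Step 1: a small section.} Write $V=V_+-V_-$, with $V_+=bM_-+\sum a_iN'_i$ and $V_-=\sum a_iN''_i$. Put $V'=bM_++V_-$. By \eqref{eq:parallelogram} there is an isometry
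\begin{equation}\label{eq:complement}
V+V'\simeq\sum_ia_iG_i .
\end{equation}
Hence, with $G'=G+N''$, both differences $\sum a_i\overline{G'_i}-\overline V_\pm$ are nef. It follows that
$$\overline V_+^{\,em}\cdot\overline V_-\le\Big(\sum_ia_i\overline{G'_i}\Big)^{em+1}\le C\Big(\prod_ia_i^e\Big)\sum_ia_i\big(\overline{G'}|_{Y_{t_i}}\big)^{e+1}.$$
Up to a bounded error, $(\overline{G'}|_{Y_t})^{e+1}$ is the height of the Chow form of $Y_t$ \cite{BGS}. On a dense open subset of $T$ the Chow form is given by a morphism, so this height is $O(1+h(t))$. Theorem \ref{thm:yuan} and Lemma \ref{lem:volume} now give $k\ge1$ and a nonzero section $\sigma$ of $kV$ with
\begin{equation}\label{eq:small}
h(\sigma)\le CkS.
\end{equation}

\emph{Step 2: the index is large.} Let $\iota$ be the index of $\sigma$ at $y$ with weights $ka_i$. Choose a multi-index $j=(j_1,\dots,j_m)$ attaining it in the coordinates $u$. The corresponding Taylor coefficient is a well-defined nonzero element $\partial\sigma$ of the fibre of $kV$ at $y$.

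Fix a place $v$. The bundle $V'$ is a sum of at most $C\sum a_i$ pullbacks of $L$ and $N''$. For each summand, pull back the element of a fixed basis which is $v$-adically largest at the image of $y$. The product is a section $\psi$ of $V'$ with
$$\|\psi\|_{v,\sup}\le\exp\Big(c_v\sum a_i\Big)\|\psi(y)\|_v,\qquad h(\psi)\le C\sum a_i.$$
By \eqref{eq:complement}, $\sigma\psi^k$ is a section of $k\sum a_iG_i$. Its $j$-th Taylor coefficient is $\partial\sigma\cdot\psi(y)^k$. Trivialize each $G_i$ by the basis section which is largest at $y_i$, and apply Cauchy's inequality on the polydiscs of Lemma \ref{lem:radius}. We obtain
$$\log\|\partial\sigma\|_v\le\log\|\sigma\|_{v,\sup}+c_vk\sum_ia_i+\sum_i|j_i|\log(1/r_v(y_i)).$$
Sum over $v$, and use \eqref{eq:small} together with $1+h(y_i)\le CR/a_i$. The result is
$$-k\,h_V(y)\le CkS+CkR\,\iota .$$
By \eqref{eq:negative} and \eqref{eq:S}, $\iota$ is bounded below by a positive constant.

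\emph{Step 3: the product theorem.} Let $G_T$ be very ample on $T$. Put $G''=p^*\OO(1)+t^*G_T$, with the pulled-back standard metrics. It is big by Lemma \ref{lem:family}(a). So there are $\kappa\ge1$ and a nonzero section $\varphi$ of $\kappa G''-G$, independent of our choices, and $\varphi(y_i)\ne0$ once $n_1$ is large. Then
$$\sigma'=\sigma\,\psi^k\prod_i\varphi_i^{ka_i}$$
is a nonzero section of $k\kappa\sum a_iG''_i$ on $Z$, of height at most $CkS$. On $Y_{t_i}$, the bundle $t^*G_T$ is a constant metrized line of height $h(t_i)+O(1)$. Choosing generators of these lines makes $\sigma'$ a section of $k\kappa\sum a_i\,p_i^*\OO(1)$, still of height at most $CkS$.

Let $\Phi$ be the norm of $\sigma'$ along $Z\to(\PP^e)^m$. This is a nonzero form of multidegree $d_i=\delta^m\kappa ka_i$. Its sup norms are at most the $\delta^m$-th powers of those of $\sigma'$, and they bound its coefficients. So $h(\Phi)\le CkS$. The pullback of $\Phi$ to the normal variety $Z$ is divisible by $\sigma'$, and $Z\to(\PP^e)^m$ is \'etale at $y$. Hence $\Phi$ has index at least $\iota/(\delta^m\kappa)$ at the image of $y$, with weights $d_i$.

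The ratios $d_i/d_{i+1}\sim H_{i+1}/H_i$ tend to infinity, so Theorem \ref{thm:product} applies. For some $i$ it gives a nonzero form $\Psi$ of bounded degree, vanishing at $p(y_i)$, with
$$h(\Psi)\le CS/a_i=o(H_i).$$
This contradicts Lemma \ref{lem:family}(d).
\end{proof}

\section{Successive minima}

We now apply Proposition \ref{prop:main} to projective bundles. Suppose that $P_n$ is generic in $A$. Since $P_n\equiv\tau(t_n)$ modulo $B$, the map $T\to A/B$ induced by $\tau$ is then dominant. We compute $\eta$ at a point $t\in T^\circ(\C)$ which is generic over $\Qb$. The coset $B_t=B+\tau(t)$ is the base change to $\C$ of the generic fibre of $A\to A/B$. Translation identifies $\NS(B_t)$ with $\NS(B)$. Automorphisms of $\C$ over $\Qb(A/B)$ act trivially on this group, and so preserve $\alpha$.

\subsection{The first minimum}

\begin{proposition}\label{prop:first}
Let $P_n\in\Gamma$ be generic in $A$, with a direction. For any points $x_n\in X_F$ above $P_n$,
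$$\liminf h_F(x_n)/H_n\ge\mu_{\min}(F).$$
\end{proposition}

\begin{proof}
Suppose that $h_F(x_n)\le(\mu_{\min}(F)-\varepsilon)H_n$ along a subsequence. Since $\OO(1)+c\pi^*L$ is ample for large $c$, we have $h(x_n)=O(H_n)$. So Section \ref{sec:estimates} applies with $X=X_F$.

Let $N=x^*\OO(1)$ and $X_t=x(Y_t)$. The map $Y_t\to X_t$ is birational. Pulling back a positive metric on $\OO(1)+c\pi^*L$ therefore shows that $N$ is fibrewise positive. By Proposition \ref{prop:main}, it is enough to prove that $\alpha(\eta(N))\ge\mu_{\min}(F)$.

Let $F_t=F|_{B_t}$, which is torsion-free. Its Harder--Narasimhan filtration is unique, so it descends to the generic fibre of $A\to A/B$. It then extends to a filtration of $F$ by saturated subsheaves, with the same slopes. Thus $\mu_{\min}(F_t)\ge\mu_{\min}(F)$.

The variety $X_t$ is closed in $\operatorname{Proj}\Sym F_t$ and maps onto $B_t$. For large $k$, the sheaf $\pi_*\OO_{X_t}(k)$ is therefore a torsion-free quotient of $\Sym^kF_t$. By Riemann--Roch, its rank and its first Chern class are
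$$\frac{d_N}{f!}\,k^f+O(k^{f-1})\qquad\text{and}\qquad\frac{d_N}{f!}\,\eta(N)\,k^{f+1}+O(k^f).$$
Its slope is thus $k\,\alpha(\eta(N))+O(1)$. Applying \eqref{eq:sym} on $B_t$ gives $\alpha(\eta(N))\ge\mu_{\min}(F_t)$, as required.
\end{proof}

\subsection{The higher minima}

\begin{proof}[Proof of Theorem \ref{thm:minima}]
Fix $i$. Let $F'\subset F$ be the step of the Harder--Narasimhan filtration with $\mu_{\min}(F')=\mu_i$. Then $F/F'$ has rank at most $i-1$. For large $n$, the sheaf $F'$ is a subbundle of $F$ near $P_n$. Among any $i$ independent lines in $F_{P_n}^\vee$, some line $x$ therefore restricts to a nonzero line $x'$ in the dual of $F'_{P_n}$.

On the closure of the graph of the projection $X_F\dashrightarrow X_{F'}$, the inclusion $F'\subset F$ induces a map $\OO_{X_{F'}}(1)\to\OO_{X_F}(1)$. This map is nonzero at $(x,x')$, so $h_F(x)\ge h_{F'}(x')-O(1)$. Proposition \ref{prop:first} for $F'$ gives
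\begin{equation}\label{eq:lower}
\liminf\lambda_i(F,P_n)/H_n\ge\mu_i .
\end{equation}

For the opposite inequality, choose $c$ such that $F\otimes L^c$ is generated by a space of sections $W$. For $P\in U$, this identifies the lines in $F_P^\vee$ with the lines in an $r$-dimensional subspace $W_P\subset W^\vee$. The line corresponding to $x$ has height $h_F(x)+c\hh(P)+O(1)$. The Pl\"ucker coordinates of $W_P$ are values of sections of $\det F\otimes L^{rc}$, so
$$h(W_P)\le h_{\det F}(P)+rc\hh(P)+O(1).$$
By the absolute Siegel lemma \cite{RT}, $W_P$ has a basis over $\Qb$ whose heights have sum at most $h(W_P)+O(1)$. Hence
$$\limsup\sum_i\lambda_i(F,P_n)/H_n\le\alpha(\det F)=\sum_i\mu_i .$$
Together with \eqref{eq:lower}, this proves the theorem.
\end{proof}

\subsection{Hyperplane sections}
For Theorem \ref{thm:sharp} we need the semistability of the syzygy bundle $E=\ker(H^0(L)\otimes\OO_A\to L)$. Stability of such bundles on abelian varieties is due to Caucci and Lahoz \cite{CL}. We include the short argument for our case, which rests on Green's vanishing theorem \cite{Green}.

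\begin{lemma}\label{lem:syzygy}
If $A$ has Picard number one, then $E$ is semistable of slope $-1/\nu$.
\end{lemma}

\begin{proof}
The bundle $E$ has rank $\nu$ and determinant $-L$, and $\alpha(L)=1$. Let $E'\subset E$ have rank $j\ge1$ and determinant $-D$. It gives a nonzero section $w$ of $\bigwedge^jE\otimes D\subset\bigwedge^jH^0(L)\otimes D$. Pair $w$ with the wedge of the evaluations at $j$ general points of $A$. The result is a nonzero section of $D$, because the evaluations span $H^0(L)^\vee$. It vanishes at those $j$ points, by the definition of $E$. So $h^0(D)\ge j+1$.

Write $D\equiv\lambda L$. Then $\lambda>0$ and $h^0(D)=\lambda^{\dim A}(\nu+1)$. If $\lambda<1$, this gives $j\le\lambda(\nu+1)-1<\lambda\nu$. If $\lambda\ge1$, then $j\le\nu\le\lambda\nu$. In both cases the slope $-\lambda/j$ of $E'$ is at most $-1/\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
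Take $F=E^\vee$. Then $X_F$ is the variety of pairs $(P,D)$ with $P\in D$, and $h_F(P,D)=h(D)+O(1)$. By Lemma \ref{lem:syzygy}, all slopes of $F$ equal $1/\nu$.

If the bound fails, there are $P_n\in\Gamma\cap D_n$ with $\hh(P_n)\ge(\nu+\varepsilon)h(D_n)+n$. Pass to a subsequence which has a direction and is generic in its closure. Since $A$ is simple, Lemma \ref{lem:dominant}, with $T$ a point and $Q_n=P_n$, shows that this closure is $A$. Theorem \ref{thm:minima} gives $\liminf h(D_n)/H_n\ge1/\nu$, a contradiction.

For sharpness, take $P_n=nP$ with $P\in\Gamma$ of infinite order, and pass to a generic subsequence in the same way. Theorem \ref{thm:minima} provides $D_n\ni P_n$ with $h(D_n)\sim\hh(P_n)/\nu$.
\end{proof}

\section{Ramified covers}

When $\pi$ is generically finite, every line bundle is fibrewise positive. We can then apply Proposition \ref{prop:main} to a bundle and to its inverse, which turns the inequality into a limit formula.

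\begin{proof}[Proof of Theorem \ref{thm:covers}]
Suppose that the theorem fails for some $\varepsilon$. There are only countably many closed subsets of $X$ over $\Qb$. So there is a generic sequence $x_n\in X$, with $P_n=\pi(x_n)\in\Gamma$, such that
\begin{equation}\label{eq:fail}
\Big|h_N(x_n)-\frac1d\,q_{\pi_*c_1(N)}(P_n)\Big|\ge\varepsilon H_n+n .
\end{equation}
Since $\pi^*L$ is big, we have $h(x_n)=O(1+H_n)$, and \eqref{eq:fail} forces $H_n\to\infty$. The sequence $P_n$ is generic in $A$. Pass to a subsequence with a direction, apply Lemma \ref{lem:family}, and choose $t$ and $B_t$ as in Section 4.

The scheme $\pi^{-1}(B_t)$ is the base change to $\C$ of the generic fibre of $X\to A/B$, which is integral. It is therefore reduced. Its components have dimension $g$, and automorphisms of $\C$ over $\Qb(A/B)$ permute them transitively. So they all have the same degree over $B_t$, and the restrictions of $c_1(N)$ to them all have the same push-forward in $\NS(B)$. These degrees add up to $d$, and these classes add up to $\pi_*c_1(N)|_B$.

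By Lemma \ref{lem:family}, $Y_t$ maps birationally onto one of these components. Hence $f=0$ and
$$\eta(\pm x^*N)=\pm\frac1d\,\pi_*c_1(N)|_B .$$
Proposition \ref{prop:main}, for both signs, gives $h_N(x_n)/H_n\to\frac1d\,\alpha(\pi_*c_1(N))$. Since $q_D(P_n)/H_n\to\alpha(D)$ for every $D$, this contradicts \eqref{eq:fail}.
\end{proof}

If $X$ is of general type, the Bombieri--Lang conjecture predicts that its points over a number field are not Zariski dense. Theorem \ref{thm:covers} does not prove this. Our argument treats all algebraic points of a fibre alike and never uses their fields of definition. It shows that the points of a generic fibre above $\Gamma$ have asymptotically equal heights, whether or not they are Galois conjugate. It would be interesting to know whether the discriminants of their fields of definition can be brought into the estimate of Section \ref{sec:estimates}.

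\end{document}
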